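\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\ma}{\mathbf A}\newcommand{\mb}{\mathbf B}\newcommand{\md}{\mathbf D}
\newcommand{\mg}{\mathbf G}\newcommand{\mh}{\mathbf H}\newcommand{\mi}{\mathbf I}
\newcommand{\mj}{\mathbf J}\newcommand{\mk}{\mathbf K}\newcommand{\mP}{\mathbf P}
\newcommand{\mq}{\mathbf Q}\newcommand{\mr}{\mathbf R}\newcommand{\mw}{\mathbf W}
\newcommand{\one}{\mathbf 1}
\newcommand{\cN}{\mathcal N}\newcommand{\cL}{\mathcal L}
\newcommand{\norm}[1]{\|#1\|}
\newcommand{\en}[1]{[\![#1]\!]}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\hs}{\hat\sigma}
\newcommand{\OPT}{\mathrm{OPT}}
\DeclareMathOperator{\im}{im}\DeclareMathOperator{\nnz}{nnz}
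\DeclareMathOperator{\Diag}{Diag}\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\dist}{dist}

\title{Solving Linear Programs with Fewer Linear System Solves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We give a randomized algorithm that solves a linear program with an $m\times n$ constraint
matrix $\ma$ of rank $n$ to accuracy $\epsilon$ using
$O(\sqrt n\,\log(2m/n)\log m\cdot\log(mU/\epsilon))$ linear system solves in expectation, where
$U$ measures the scale of the input. Each solve is accompanied by $O(\nnz(\ma))$ further work,
and the output is always correct. The previous best explicit bound, due to Lee and Sidford
(2019), has $\log^{13}m$ in place of $\log(2m/n)\log m$.

We also prove that a deterministic algorithm which sees $\ma$ only through matrix-vector
products and linear system solves needs $\Omega(\min\{n,m-n,\sqrt m\})$ of them, even for
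constant relative accuracy. In this model Renegar's $\sqrt m$ rate is therefore optimal up to a
logarithmic factor when $\sqrt m\le n\le m/2$, and the $\sqrt n$ rate cannot be obtained
without randomness.
\end{abstract}

\section{Introduction}

For $\ma\in\R^{m\times n}$, $b\in\R^n$, $c\in\R^m$, and bounds $l_i\in\R\cup\{-\infty\}$,
$u_i\in\R\cup\{+\infty\}$, consider the linear program
\begin{equation}\label{eq:lp}
\OPT=\min\{c^\top x\ :\ \ma^\top x=b,\ l\le x\le u\}.
\end{equation}
This form contains minimum cost flow, and for $l=0$, $u=\infty$ it is dual to a program with
$n$ variables and $m$ inequalities. Interior point methods reduce \eqref{eq:lp} to computing
vectors $(\ma^\top\md\ma)^{-1}v$ for positive diagonal matrices $\md$. We call one such
computation a \emph{solve}. The cost of a solve depends heavily on the structure of $\ma$, so
the number of solves is the natural structure-free measure of such a method.

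Nesterov and Nemirovskii \cite{NN} showed that an $n$-dimensional convex program can be solved
in $O(\sqrt n\log(1/\epsilon))$ Newton steps on a universal barrier, whose derivatives are hard
to compute. Lee and Sidford \cite{LS} obtained this rate for \eqref{eq:lp} from solves alone, at
the price of a factor $\log^{13}m$. In this paper we lower the price to $\log(2m/n)\log m$, and
we determine how well deterministic methods can do when solves are used as a black box.

\subsection{Previous Work}

Write $L=\log(mU/\epsilon)$, with $U$ defined in Section~\ref{sec:results}. The table compares
bounds on the number of solves.
\begin{center}
\begin{tabular}{|c|l|c|c|}\hline
Year & Author & Number of solves & Algorithm\\\hline\hline
1988 & Renegar \cite{Ren} & $O(\sqrt m\,L)$ & deterministic\\\hline
2019 & Lee and Sidford \cite{LS} & $O(\sqrt n\log^{13}m\cdot L)$ & randomized\\\hline
 & This paper & $O(\sqrt n\log(2m/n)\log m\cdot L)$ & randomized\\\hline
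 & This paper & $\Omega(\min\{n,m-n,\sqrt m\})$ & any deterministic black box\\\hline
\end{tabular}
\end{center}

Much later work reduces the cost of an iteration through data structures
\cite{CLS,BLSS,BLL}. For tall matrices these methods keep the $\widetilde O(\sqrt n)$ iteration
count, with unspecified logarithmic factors. Polynomially fewer iterations are known for special
problems, such as those defined by $M$-matrices \cite{Vla,LST}. Song and Zhang \cite{SZ} recently
improved the self-concordance parameter of the Lewis weight barrier of \cite{LS} to
$O(n\log^2m)$. For inequality form programs this gives $O(\sqrt n\log m\cdot L)$ Newton steps.
Each step needs derivatives of the barrier, and hence precise Lewis weights (see
\cite{GSZ,Pad}), which are not known to be computable from $O(\log m)$ solves. To our knowledge
no exponent below $13$ has been stated for the number of solves.

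Iteration lower bounds are known for particular interior point methods \cite{TY,DNT}, and there
are oracle lower bounds for methods that use only matrix-vector products \cite{DK}. We know of
no earlier lower bound that allows solves with an arbitrary choice of $\md$.

\subsection{Our Results}\label{sec:results}

We work in the setting of \cite{LS}: $m\ge2$, the matrix $\ma$ has rank $n$ and no zero row,
and for each $i$ we have $l_i<u_i$ with at least one of the two finite. We are given a point
$x_0$ in $\Omega^\circ=\{x:\ma^\top x=b,\ l<x<u\}$. Arithmetic and solves are exact, and we may
evaluate elementary functions and sample Gaussians. Let
$\dist_i(x)=\min\{x_i-l_i,u_i-x_i\}$ and
\[
U=\max\Big\{\norm c_\infty,\ \max_i\frac1{\dist_i(x_0)},\
\sup_{x\in\Omega^\circ}\max_i\dist_i(x)\Big\}.
\]
We assume that $U$ is finite and known. It is at least $1$, and it is at most the parameter $U$
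of \cite[Theorem 1]{LS}.

\begin{thm}[Linear Programming]\label{thm:main}
There is a randomized algorithm that, given $x_0$ and $\epsilon\in(0,1]$, outputs
$x\in\Omega^\circ$ with $c^\top x\le\OPT+\epsilon$. The output is always correct, and the
expected number of solves is
\[
O\big(\sqrt n\cdot\log(2m/n)\cdot\log m\cdot\log(mU/\epsilon)\big).
\]
The rest of the computation takes $O(\nnz(\ma))$ work and $O(\log m)$ depth per solve.
\end{thm}

This improves the work and the depth in \cite[Theorem 1]{LS} by a factor of at least
$\log^{11}m$. For our second result, a \emph{black box algorithm} receives $b,c,l,u,x_0$ and
learns about $\ma$ only by asking for $\ma y$, $\ma^\top v$, or $(\ma^\top\md\ma)^{-1}y$, with
$y$, $v$ and the positive diagonal $\md$ of its choice. Its other computation is unrestricted.
Renegar's method and the algorithm of Theorem~\ref{thm:main} are of this type.

\begin{thm}[Deterministic Lower Bound]\label{thm:lower}
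Every deterministic black box algorithm that estimates $\OPT$ to within $8m$ makes
$\Omega(\min\{n,m-n,\sqrt m\})$ queries on some instance with $\ma^\top\ma=\mi$, $c=-\one$,
$x_0=\one$, $l=0$ and $u=600\sqrt m\cdot\one$.
\end{thm}

The $n$ products $\ma\one_i$ reveal $\ma$, and Renegar's method takes $O(\sqrt m\log m)$ queries
on these instances. So Theorem~\ref{thm:lower} is tight up to a factor $\log m$ for $n\le m/2$.
For $m=n^2$, deterministic algorithms need $\Omega(n)$ queries while
Theorem~\ref{thm:main} uses $O(\sqrt n\log^3n)$.

The bound one would most like is $O(\sqrt n\,L)$ solves, with no further logarithm.
Theorem~\ref{thm:lower} refutes it for deterministic black box algorithms. For randomized
algorithms we fall short of it by the factor $\log(2m/n)\log m$, and we prove no lower bound.
We also claim no improvement on the running times of the data structure based solvers above.

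\subsection{Overview of the Approach}

We follow a central path whose weights are regularized $\ell_p$ Lewis weights, with $p$ slightly
below $1$. This idea, the barriers we use, and the use of a mixed norm are from \cite{LS}. Our
form of the regularization is from \cite{BLL}. The method of \cite{LS} recomputes the weights to
accuracy $\log^{-3}m$ in every step, using $\log^8m$ solves, and pursues them through an online
game that restricts the step length to $n^{-1/2}\log^{-5}m$. We proceed differently.

\medskip\noindent\textbf{Weights as unknowns.} We linearize the equation that defines the
weights together with the centrality condition. The relative change $\beta$ of the weights then
solves a linear system $\mj\beta=y$. Although $\mj$ is not symmetric, it is coercive
(Lemma~\ref{lem:J}). As a result the slacks and the matrix $\ma^\top\md\ma$ move much less than
the weights do, and steps of length $n^{-1/2}/\log(2m/n)$ are safe.

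\medskip\noindent\textbf{Estimating changes.} We never form $\mj$. We apply it approximately with
one Gaussian vector at a time, so that the noise is proportional to the change in
$\ma^\top\md\ma$. Estimating changes of leverage scores, rather than the scores themselves, goes
back to the cutting plane method of Lee, Sidford and Wong \cite{LSW}; see also \cite{JLSW}.
Coercivity controls exactly this noise, and an averaged stochastic iteration in the style of
\cite{PJ} finds $\beta$ with $O(\log m)$ solves.

\medskip\noindent\textbf{Correcting in proportion.} Errors in the estimated scores accumulate,
and resetting all of them would move the weights too far. We correct each coordinate only by an
amount proportional to the error that the last step could have caused there. An exponential
potential, a device also used in \cite{LS,CLS}, shows that this suffices.

\medskip\noindent\textbf{The lower bound.} We build a resisting oracle, in the tradition of
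\cite{NY}. It keeps two positive vectors, one that may still lie in $\ker\ma^\top$ and one that
may still lie in $\im\ma$. Any query can be evaded by adding to each a spike of height about
$\sqrt m$ on a fresh coordinate, and there is room to do so $\Omega(\sqrt m)$ times.

\subsection{Paper Organization}

Section~\ref{sec:notation} fixes notation. Section~\ref{sec:path} analyzes one step along the
path, and Section~\ref{sec:track} shows how to compute it. Theorem~\ref{thm:main} is proved in
Section~\ref{sec:alg} and Theorem~\ref{thm:lower} in Section~\ref{sec:lower}.

\section{Notation}\label{sec:notation}

\textbf{Vectors and Matrices:} Scalar operations act on vectors coordinatewise, and so does
$O(\cdot)$. We write $\mw=\Diag(w)$, and likewise for other letters. The all-ones vector is
$\one$ and the $i$th unit vector is $\one_i$. The entrywise square of $\mP$ is $\mP^{(2)}$.

\medskip\noindent\textbf{Parameters:} For a small absolute constant $\kappa>0$ let
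\begin{gather*}
\tau=\frac nm,\qquad \eta=\frac1{50\log(4m/n)},\qquad q=\frac{\log(4m)}{\kappa},\\
\vartheta=\kappa\sqrt\eta,\qquad r=\kappa^2\eta,\qquad k=\lceil q/\kappa^3\rceil .
\end{gather*}
Thus $\eta\le1/69$ and $q\eta\ge1$. In Sections~\ref{sec:path} and~\ref{sec:track} the constants
in $O(\cdot)$, $\Omega(\cdot)$ and $\lesssim$ do not depend on $\kappa$. We fix $\kappa$ last.

\medskip\noindent\textbf{Norms:} For $w>0$ let $\ip v{v'}_w=\sum_iw_iv_iv_i'$, with norm
$\norm\cdot_w$. For the current weights $w$ put
\[
\norm v_+=\norm v_\infty+\norm v_w,\qquad \norm v_*=\norm v_\infty+\eta^{-1/2}\norm v_w .
\]

\medskip\noindent\textbf{Probability:} A centered variable $N$ is \emph{$s$-subgaussian} if
$\E e^{tN}\le e^{t^2s^2/2}$ for all $t$. We use three standard facts.
\begin{itemize}
\item[(P1)] If $|Z|\le|Y|$ with $Y\sim N(0,s^2)$, then $Z-\E Z$ is $O(s)$-subgaussian. If $N$ is
$s$-subgaussian, then $\E e^{t|N|}\le e^{O(ts+t^2s^2)}$ for $t\ge0$.
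\item[(P2)] If each $N_j$ is $s_j$-subgaussian given the past, with $s_j$ determined by the past,
then $\Pr[\,|\sum_jN_j|>\sqrt{2qV}\text{ and }\sum_js_j^2\le V\,]\le2e^{-q}$.
\item[(P3)] For $\delta\in(0,1]$, the mean of $j$ independent squared standard Gaussians lies
outside $(e^{-\delta},e^\delta)$ with probability at most $2e^{-\Omega(j\delta^2)}$.
\end{itemize}

\section{Weighted Path Finding}\label{sec:path}

In this section we define the invariants of the algorithm and show that a step preserves them
whenever its weight change approximately solves one linear system.

\subsection{Preliminaries}

If only $l_i$ or only $u_i$ is finite, let $\phi_i(x)$ be $-\log(x-l_i)$ or $-\log(u_i-x)$
respectively, and let $\varrho_i=0$. Otherwise let $\varrho_i=\pi/(u_i-l_i)$ and
$\phi_i(x)=-\log\cos(\varrho_i(x-\frac{l_i+u_i}2))$. In every case
$\phi_i''=(\phi_i')^2+\varrho_i^2$. At the current point $x$ we abbreviate
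\[
a=\phi'/\sqrt{\phi''},\qquad \omega=\varrho/\sqrt{\phi''},\qquad\text{so that}\quad a^2+\omega^2=1.
\]

\begin{lem}[Barrier Facts]\label{lem:barrier}
The following hold in each coordinate.
\begin{enumerate}
\item $|\phi'|\le1/\dist\le\sqrt{\phi''}$.
\item Let $|\delta|\le1/2$, $x'=x+\delta/\sqrt{\phi''(x)}$ and
$\tilde\delta=\tan(\omega\delta)/\omega=\delta+O(\omega^2|\delta|^3)$, with
$\tilde\delta=\delta$ if $\omega=0$. Then $l<x'<u$ and
\[
\frac{\phi'(x')}{\sqrt{\phi''(x)}}=\frac{a+\omega^2\tilde\delta}{1-a\tilde\delta},\qquad
\frac{\phi''(x')}{\phi''(x)}=\frac{1+\omega^2\tilde\delta^2}{(1-a\tilde\delta)^2}.
\]
\item If $|e|\le1/10$ and $l\le x^*\le u$, then $(a-e)\sqrt{\phi''(x)}\,(x^*-x)\le2$.
\end{enumerate}
\end{lem}
\begin{proof}
For the logarithmic barriers (1) holds with equality. Otherwise
$|\phi'|=\varrho\cot(\varrho\dist)$ and $\sqrt{\phi''}=\varrho/\sin(\varrho\dist)$ with
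$\varrho\dist\le\pi/2$. This gives (1), and also $\sqrt{\phi''}\dist\le\pi/2$.

For (2), the function $\psi(\delta)=\phi'(x')/\sqrt{\phi''(x)}$ solves $\psi'=\psi^2+\omega^2$
with $\psi(0)=a$. The first formula is the solution of this equation and the second is its
derivative. They are finite for $|\delta|\le1/2$, whereas $\phi'$ diverges at $l$ and $u$.

For (3), assume $a\ge0$ by reflection, so that $u$ is the nearer endpoint, and put
$h=\sqrt{\phi''}(x^*-x)$. If $h\ge0$ then $h\le\pi/2$. If $h<0$, the product is positive only
when $a<e\le1/10$, and then $|h|\le\sqrt{\phi''}(u-l)=\pi/\omega\le4$.
\end{proof}

\subsection{Measuring Centrality}

A \emph{state} consists of $x\in\Omega^\circ$, a slack $s\in c+\im\ma$, a path parameter
$\mu>0$, weights $w>0$, and a vector $\hs>0$. Let $d=(\mu w)^{-1-2\eta}/\phi''(x)$, let $\mP$ be
the orthogonal projection onto $\im(\md^{1/2}\ma)$, and let $\sigma>0$ be its diagonal, the
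vector of \emph{leverage scores}. We want $s+\mu w\phi'=0$ and $w=\sigma+\tau$. The algorithm
does not know $\sigma$, and $\hs$ is its estimate. We measure three errors,
\[
e=\frac s{\mu w\sqrt{\phi''}}+a,\qquad z=\frac{\hs+\tau}w-1,\qquad\theta=\log\frac\hs\sigma .
\]

\begin{defn}[Good State]
A state is \emph{good} if $\norm e_*\le\kappa r$, $\norm z_*\le r$ and
$\norm\theta_\infty\le3\vartheta$.
\end{defn}

Until the end of Section~\ref{sec:track} we fix a good state. Since $\sum_i\sigma_i=n$ and
$\sigma\le1$, it satisfies
\begin{equation}\label{eq:basic}
(\sigma+\tau)/w=1+O(\vartheta),\qquad\tau/2\le w\le3,\qquad\norm w_1\le3n,\qquad
0.9\le w^{2\eta}\le1.1 .
\end{equation}
Let $\mq$ be the $\ip\cdot\cdot_w$-orthogonal projection onto
$\im(\Diag(w\sqrt{\phi''})^{-1}\ma)$. Applying $\mP$ or $\mq$ takes one solve. If $v\in\im\mq$
then $w_iv_i^2\le\tilde\sigma_i\norm v_w^2$, where $\tilde\sigma$ is the vector of leverage
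scores for the diagonal $1/(w\phi'')$ in place of $d$. By \eqref{eq:basic} we have
$\tilde\sigma\le2\sigma\lesssim w$. Hence
\begin{equation}\label{eq:Q}
\norm{\mq v}_\infty\lesssim\norm{\mq v}_w\qquad\text{for all }v.
\end{equation}

Suppose that $d$ changes by a relative amount $h\in\R^m$. We measure the overall effect on
$\ma^\top\md\ma$, and the effect seen by coordinate $i$, by
\[
\norm h_{\mP}=\norm{\mP\mh\mP}_F=(h^\top\mP^{(2)}h)^{1/2},\qquad
f_i(h)=\norm{\mP\mh\mP\one_i}_2/\sqrt{\sigma_i}.
\]
As $\norm{\mP\one_i}_2^2=\sigma_i$ and $(\mP^{(2)}h)_i=\ip{\mP\one_i}{\mP\mh\mP\one_i}$, we have
\begin{equation}\label{eq:f}
|\mP^{(2)}h|\le\sigma f(h),\qquad \norm{f(h)}_\infty\le\norm h_\mP=\norm{f(h)}_\sigma .
\end{equation}
The rows of $\mP^{(2)}$ are nonnegative with sums $\sigma$, so
$0\preceq\mP^{(2)}\preceq\Diag(\sigma)$. With \eqref{eq:basic} this gives
\begin{equation}\label{eq:P2}
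\norm{\mw^{-1}\mP^{(2)}h}_+\le\norm{(\sigma/w)f(h)}_+\lesssim\norm h_\mP\lesssim\norm h_w .
\end{equation}

\subsection{The Weight Equation}

Fix a number $\alpha$ with $|\alpha|\le r/\sqrt n$, by which we intend to change $\mu$. Let
$y=z-\alpha\one$ and $t=\tau/w$, and define
\begin{gather*}
\mb=\mw^{-1}(\mP^{(2)}+\tau\mi),\qquad\mk=\Diag(\omega^2+\eta)+\Diag(a)\,\mq\Diag(a),\\
\mj=\mb+2(\mi-\mb)\mk .
\end{gather*}
Both $\mb$ and $\mk$ are self-adjoint for $\ip\cdot\cdot_w$, with
$0\preceq\mb\preceq1.05\,\mi$ and $\eta\mi\preceq\mk\preceq1.02\,\mi$. Put
$\en\beta^2=\ip\beta{(\mb+\mk)\beta}_w$ and $h(\beta)=\beta-2\mk\beta$. Expanding $\mb$ gives
\begin{equation}\label{eq:Jsplit}
\mj\beta=t\beta+2(1-t)\mk\beta+\mw^{-1}\mP^{(2)}h(\beta)=g\beta+\mr\beta,
\end{equation}
where $g=t+2(1-t)(\omega^2+\eta)$ and $\mr\beta=2(1-t)a\,\mq(a\beta)+\mw^{-1}\mP^{(2)}h(\beta)$.

\begin{lem}[Coercivity]\label{lem:J}
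We have $(t+\omega^2+\eta)/5\le g\le4$ and $\norm y_+\lesssim r$. For all $\beta$,
\begin{enumerate}
\item $\ip\beta{\mj\beta}_w\ge\en\beta^2/3$ and $\en\beta^2\ge\eta\norm\beta_w^2$;
\item $\norm{g\beta}_w+\norm{\mq(a\beta)}_++\norm{h(\beta)}_\mP+\norm{\mr\beta}_+\lesssim\en\beta$;
\item $|\ip\beta y_w|\lesssim r\en\beta$.
\end{enumerate}
\end{lem}
\begin{proof}
We have $0<t<1+z\le1+r$. The bounds on $g$ follow by treating $t\le1/2$ and $t>1/2$ separately.
The bound on $y$ follows from $\norm w_1\le3n$.

(1) Let $X=\ip\beta{\mb\beta}_w$ and $Y=\ip\beta{\mk\beta}_w\ge\eta\norm\beta_w^2$. Then
\[
2\ip{\mb\beta}{\mk\beta}_w\le2\sqrt{1.05X\cdot1.02Y}\le\tfrac23X+\tfrac53Y,
\]
so $\ip\beta{\mj\beta}_w=X+2Y-2\ip{\mb\beta}{\mk\beta}_w\ge(X+Y)/3$.

(2) By definition,
$\en\beta^2=\sum_iw_i(t_i+\omega_i^2+\eta)\beta_i^2+\norm\beta_\mP^2+\norm{\mq(a\beta)}_w^2$.
Now use $g^2\lesssim t+\omega^2+\eta$, the bounds \eqref{eq:Q} and \eqref{eq:P2}, and
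$\norm{\mk\beta}_w^2\le1.02Y$.

(3) First, $|\ip\beta z_w|\le\norm\beta_w\sqrt\eta\,r\le r\en\beta$. Next,
$\mb\one=(\sigma+\tau)/w=\one+O(\vartheta)$ and $\ip\one{\mb\one}_w=2n$. Therefore
$|\ip\beta\one_w|\le\sqrt{2nX}+O(\vartheta\sqrt n)\norm\beta_w\lesssim\sqrt n\,\en\beta$.
\end{proof}

\subsection{Changing $x$, $w$ and $\mu$}

The \emph{step} defined by $\beta\in\R^m$ sets $\nu=(\mi-\mq)e-\mq(a\beta)$,
$\delta=-a\beta-\nu$, and
\[
x'=x+\frac\delta{\sqrt{\phi''}},\quad s'=s+\mu w\sqrt{\phi''}\,(\nu-e),\quad
\mu'=\frac\mu{1+\alpha},\quad w'=(1+\alpha)(1+\beta)w .
\]
Primes denote quantities after the step, and we put $\chi=d'/d-1$. Since
$\delta=-(\mi-\mq)(a\beta+e)$ we have $\ma^\top x'=b$. Since $\nu-e\in\im\mq$ we have
$s'\in c+\im\ma$. The step is \emph{admissible} if $\norm\beta_\infty\le1/4$,
$\norm\delta_\infty\le1/2$ and $\norm\chi_\infty\le1/2$. Then $x'\in\Omega^\circ$, and the norms
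defined by $w$ and $w'$ agree up to a factor $2$. Given an estimate $p$ of
$\mw^{-1}\mP^{(2)}\chi$, we complete the new state by
\begin{equation}\label{eq:hs}
\hs'=(1+\chi)(\hs-wp).
\end{equation}

\begin{lem}[One Step]\label{lem:step}
Suppose $\en\beta\lesssim r$ and $\norm{y-\mj\beta}_*\lesssim\kappa r$. Then the step is
admissible, $\norm\chi_\mP\lesssim r$, and $\norm{e'}_*\lesssim\kappa^2r$. If also
$\norm{p-\mw^{-1}\mP^{(2)}\chi}_*\lesssim\kappa r$, then $\norm{z'}_*\lesssim\kappa r$.
\end{lem}
\begin{proof}
Call $v$ \emph{small} if $\norm v_+\lesssim r$, and \emph{negligible} if
$\norm v_*\lesssim\kappa^2r$. We write $\approx$ for equality up to a negligible vector. By
Lemma~\ref{lem:J}, $g\beta=y-\mr\beta-(y-\mj\beta)$ is small. Hence so are $t\beta$, $\eta\beta$
and $\omega^2\beta$, and $\norm\beta_*\lesssim r/\eta=\kappa^2$. The vectors $\nu$, $\mk\beta$,
$\omega^2\delta$ and $\zeta=\omega^2\beta-a\nu$ are small too, and
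$\norm\delta_*\lesssim\kappa^2$. Since $\norm{vv'}_*\le\norm v_*\norm{v'}_\infty$, the product of
a small vector with $\beta$, with $\delta$, or with another small vector is negligible. In
particular $\tilde\delta\approx\delta$ and $\omega^2\tilde\delta^2\approx0$.

We have $s'=\mu w\sqrt{\phi''}(\nu-a)$ and $\mu'w'=(1+\beta)\mu w$. By
Lemma~\ref{lem:barrier}(2), $e'$ is therefore a bounded multiple of
\[
(\nu-a)(1-a\tilde\delta)+(1+\beta)(a+\omega^2\tilde\delta)
=\tilde\delta-\delta+\tilde\delta\zeta\approx0 .
\]
The same lemma and the identity $1-a\delta=1+\beta-\zeta$ give
\[
\frac{1+\chi}{1+\beta}=\frac{(1+\beta)^{-2\eta}}{1+\omega^2\tilde\delta^2}
\Big(\frac{1-a\tilde\delta}{1+\beta}\Big)^2\approx1-2\eta\beta-2\zeta .
\]
Here $\eta\beta+\zeta=\mk\beta-a(\mi-\mq)e$, and $\norm{(\mi-\mq)e}_*\lesssim\kappa r$ by
\eqref{eq:Q}. Consequently
\begin{equation}\label{eq:chi}
\frac{1+\chi}{1+\beta}=1-2\mk\beta+\xi,\qquad\norm\xi_*\lesssim\kappa r,\qquad
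\norm{\chi-h(\beta)}_*\lesssim\kappa r .
\end{equation}
So $\norm\chi_\infty\lesssim\kappa^2$ and the step is admissible. Also $\norm\chi_\mP\lesssim r$
by Lemma~\ref{lem:J}(2) and \eqref{eq:P2}.

Under the last hypothesis $p$ is small. Using $\hs/w=1-t+z$, then \eqref{eq:chi}, then
\eqref{eq:Jsplit},
\begin{align*}
(1+\alpha)(1+z')&=\frac{1+\chi}{1+\beta}(1-t+z-p)+\frac t{1+\beta}\\
&\approx1+z-p-t\beta-2(1-t)\mk\beta+O(|\xi|)\\
&=1+z-\mj\beta+\big(\mw^{-1}\mP^{(2)}h(\beta)-p\big)+O(|\xi|).
\end{align*}
Subtract $1+\alpha$ from both sides. The term $y-\mj\beta$ has norm $O(\kappa r)$ by
assumption. So does the bracket, by the assumption on $p$, \eqref{eq:chi} and \eqref{eq:P2}.
\end{proof}

\section{Tracking Leverage Scores}\label{sec:track}

Here we compute $\beta$ and $p$ with $O(k)$ solves, and show how to keep $\theta$ small.

\subsection{Probes}

A \emph{probe} of $h\in\R^m$ draws $\Xi\sim N(0,\mi)$, computes $X=\mP\Xi$ and $Y=\mP\mh X$ with
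two solves, and returns $\sqrt{\pi\hs/2}\,\sign(X)\,Y/w$. Note that
$Y_i\sim N(0,\sigma_if_i(h)^2)$. Using $\sign(X)$ in place of $X$ makes the noise subgaussian.

\begin{lem}[Probes]\label{lem:probe}
A probe of $h$ returns
\[
\mw^{-1}\mP^{(2)}h+(\sigma/w)\big(O(\vartheta f(h))+N\big),
\]
where the $O(\cdot)$ term is not random and each $N_i$ is $O(f_i(h))$-subgaussian. The bias has
$\norm\cdot_+$ norm $O(\vartheta\norm h_\mP)$, and
$\E\norm{(\sigma/w)N}_w^2\lesssim\norm h_\mP^2$.
\end{lem}
\begin{proof}
The pair $(X_i,Y_i)$ is Gaussian with $\E X_i^2=\sigma_i$ and $\E X_iY_i=(\mP^{(2)}h)_i$. Hence
$\E[\sign(X_i)Y_i]=\sqrt{2/(\pi\sigma_i)}\,(\mP^{(2)}h)_i$, and the mean of the probe is
$e^{\theta/2}\mw^{-1}\mP^{(2)}h$. Now apply \eqref{eq:f}, \eqref{eq:P2} and (P1).
\end{proof}

\subsection{Solving the Weight Equation}

Let $\gamma\le1/4$ be a small absolute constant, independent of $\kappa$. Starting from
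$\beta_0=0$, iterate
\[
\beta_{j+1}=\beta_j+\gamma\big(y-t\beta_j-2(1-t)\mk\beta_j-\text{a probe of }h(\beta_j)\big),
\]
and output $\bar\beta=\frac1k\sum_{j<k}\beta_j$. This takes $3k$ solves.

\begin{lem}[Weight Update]\label{lem:solver}
With probability at least $0.99$ we have $\en{\bar\beta}\lesssim r$ and
$\norm{y-\mj\bar\beta}_*\lesssim\kappa r$.
\end{lem}
\begin{proof}
By \eqref{eq:Jsplit} and Lemmas~\ref{lem:J} and~\ref{lem:probe},
$\beta_{j+1}=\beta_j+\gamma(y-\mj\beta_j-b_j-n_j)$, where
$\norm{b_j}_+\lesssim\vartheta\en{\beta_j}$. Given $\beta_j$, the entries of $n_j$ are
$O(\en{\beta_j})$-subgaussian and $\E\norm{n_j}_w^2\lesssim\en{\beta_j}^2$. Since
$\vartheta\norm{\beta_j}_w\le\kappa\en{\beta_j}$, Lemma~\ref{lem:J} gives
\begin{align*}
\E\big[\norm{\beta_{j+1}}_w^2\bigm|\beta_j\big]
&\le\norm{\beta_j}_w^2-\gamma\big(\tfrac23-O(\kappa+\gamma)\big)\en{\beta_j}^2
+O\big(\gamma r\en{\beta_j}+\gamma^2r^2\big)\\
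&\le\norm{\beta_j}_w^2-\tfrac\gamma3\en{\beta_j}^2+O(\gamma r^2).
\end{align*}
Summing, $\E\norm{\beta_k}_w^2+\E\sum_{j<k}\en{\beta_j}^2\lesssim kr^2$. Let $\bar b$ and
$\bar n$ be the averages of the $b_j$ and $n_j$. The $n_j$ are martingale differences, so
$\E\norm{\bar n}_w^2\lesssim r^2/k$. By Markov's inequality, with probability $0.995$,
\begin{equation}\label{eq:markov}
\norm{\beta_k}_w^2\lesssim kr^2,\qquad\sum_{j<k}\en{\beta_j}^2\lesssim kr^2,\qquad
\norm{\bar n}_w^2\lesssim r^2/k .
\end{equation}
Assume \eqref{eq:markov}. Then $\en{\bar\beta}\lesssim r$ and $\norm{\bar b}_*\lesssim\kappa r$.
Averaging the iteration gives
\[
y-\mj\bar\beta=\beta_k/(\gamma k)+\bar b+\bar n .
\]
The first and last terms have $\norm\cdot_w$ norm $O(r/\sqrt k)=O(\kappa\sqrt\eta\,r)$. To bound
them in $\norm\cdot_\infty$, write
\[
\beta_k=\gamma\sum_{j<k}(1-\gamma g)^{k-1-j}\,(y-\mr\beta_j-b_j-n_j)
\]
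and recall that $\eta/5\le g\le4$. The terms in $y$ contribute $O(r/\eta)$. By Lemma~\ref{lem:J}(2),
Cauchy--Schwarz and \eqref{eq:markov}, the terms in $\mr\beta_j+b_j$ contribute
$O(r\sqrt{k/\eta})$. By (P2), outside an event of probability $4me^{-q}$, the terms in $n_j$
contribute $O(r\sqrt{kq})$ and also $\norm{\bar n}_\infty\lesssim r\sqrt{q/k}$. Since
$k\ge q/\kappa^3\ge1/(\kappa^3\eta)$, both $\norm{\beta_k/k}_\infty$ and $\norm{\bar n}_\infty$
are $O(\kappa r)$.
\end{proof}

\subsection{Advancing along the Path}

The next procedure uses large absolute constants $C_1$ and $C_2$. They are chosen in this order,
before $\kappa$. All probes and Gaussian vectors are fresh.

\medskip\noindent\fbox{\parbox{0.97\linewidth}{
$\texttt{advance}(\alpha)$. For $j=0,1,2,\dots$ make the following attempt, until one is
accepted.
\begin{enumerate}
\item Compute $\bar\beta$ as in Lemma~\ref{lem:solver}, and the step that it defines. If the step
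is not admissible, set $\hat f_j=0$ and end the attempt.
\item Make $k$ probes of $\chi$ and let $\hat f_j$ be the square root of the mean of $Y^2/\hs$.
If $\norm{\hat f_j}_\infty+\norm{\hat f_j}_{\hs}>C_1r$, reset $\hat f_j=0$ and end the attempt.
\item Let $p$ be the mean of $2^jk$ probes of $\chi$ and define $\hs'$ by \eqref{eq:hs}. Accept if
$\norm{wp/\hs}_\infty\le1/2$ and, in the norm of $w'$, both $\norm{e'}_*\le\kappa r/2$ and
$\norm{z'}_*\le r/2$.
\end{enumerate}
Let $J$ be the accepted attempt. Let $\tilde\sigma$ be the mean of $k$ samples of
$(\mP'\Xi)^2$, and put
\[
\rho=C_2\vartheta\Big(\hat f_J+\sum_{j\le J}2^{-j/2}\hat f_j\Big)+\frac{\vartheta r}{\sqrt n},
\qquad\hs''=\hs'\exp\big(-\rho\,\sign(\hs'-\tilde\sigma)\big).
\]
Return the state $(x',s',\mu',w',\hs'')$.}}\medskip

The vector $\tilde\sigma$ is the usual random estimate of leverage scores \cite{SS}. Double primes
denote the errors of the returned state. Call an estimate $\hat f_j$ computed in line 2
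\emph{accurate} if $f(\chi)/2\le\hat f_j\le2f(\chi)$ before any reset. Call a run \emph{clean} if
all such estimates are accurate.

\begin{lem}[Cost and Observable Errors]\label{lem:advance}
From a good state, $\texttt{advance}$ uses $O(k)$ solves in expectation and is clean with
probability at least $1-2e^{-q}$. The returned state has $\norm{e''}_*\le\kappa r/2$ and
$\norm{z''}_*\le r$, and $\norm\rho_\infty\lesssim\vartheta r$.
\end{lem}
\begin{proof}
By (P3), each estimate is inaccurate with probability at most $2me^{-\Omega(k)}\le e^{-q}$.
Suppose that Lemma~\ref{lem:solver} succeeds in attempt $j$ and that $\hat f_j$ is accurate. By
Lemma~\ref{lem:step} and \eqref{eq:f}, the attempt passes lines 1 and 2 if $C_1$ is large. By
Lemma~\ref{lem:probe}, Markov's inequality and (P2), with probability $0.98$ we then have
\[
\norm{p-\mw^{-1}\mP^{(2)}\chi}_*\lesssim\frac{\vartheta r}{\sqrt\eta}+\frac r{\sqrt{\eta k}}
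+r\sqrt{\frac qk}\lesssim\kappa r\qquad\text{and}\qquad\norm{wp/\hs}_\infty\lesssim r .
\]
In this case the attempt is accepted, by Lemma~\ref{lem:step}. So every attempt is accepted with
conditional probability at least $0.9$. The expected number of attempts is less than $2$, and the
expected number of solves is $O(\sum_j10^{-j}2^jk)=O(k)$.

The test in line 2 gives $\norm\rho_\infty+\norm\rho_{\hs}\lesssim\vartheta r$. We have
$|z''-z'|\lesssim\rho\hs'/w'$, where $\hs'\le2w'$ and $\hs'\le3\hs$. Hence
$\norm{z''-z'}_*\lesssim\vartheta r/\sqrt\eta=\kappa r$. Finally, $e''=e'$.
\end{proof}

\subsection{Controlling the Estimation Error}

The algorithm cannot afford to compute $\theta$ after each step. We control it through the
potential
\[
\Psi=\sum_ie^{\lambda|\theta_i|},\qquad\lambda=q/\vartheta .
\]
Note that $\Psi\le e^{3q}$ implies $\norm\theta_\infty\le3\vartheta$.

\begin{lem}[Potential]\label{lem:potential}
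From a good state,
$\E[\Psi''\cdot1_{\mathrm{clean}}]\le\big(1-\frac{\kappa^2}{4\sqrt n}\big)\Psi+me^{2q}$.
\end{lem}
\begin{proof}
Fix a coordinate $i$.

\emph{The error made by a step.} Consider an attempt $j$ that reaches line 3 with an accurate
estimate. Put $f=f_i(\chi)$, so that $f\le2\hat f_{j,i}\lesssim r$. The matrix
$\mg=\mP\Diag(\chi)\mP$ has norm at most $1/2$, and
$\sigma_i'=(1+\chi_i)\ip{\mP\one_i}{(\mi+\mg)^{-1}\mP\one_i}$. Using
$(\mi+\mg)^{-1}=\mi-\mg+\mg(\mi+\mg)^{-1}\mg$ for the first equation and Lemma~\ref{lem:probe}
for the second,
\begin{align*}
\frac{\sigma_i'}{(1+\chi_i)\sigma_i}&=1-\frac{(\mP^{(2)}\chi)_i}{\sigma_i}+O(f^2),\\
\frac{\hs_i'}{(1+\chi_i)\hs_i}&=1-\frac{(\mP^{(2)}\chi)_i}{\sigma_i}+O(\vartheta f+|N_j|).
\end{align*}
Here $N_j$ is $O(s_j)$-subgaussian given everything before line 3, with $s_j=f/\sqrt{2^jk}$. If
the attempt is accepted, both ratios lie in $[1/2,2]$. As $f\lesssim\vartheta$, a clean run
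therefore has
\begin{equation}\label{eq:theta}
|\theta_i'|\le|\theta_i|+C\big(\vartheta\hat f_{J,i}+|N_J|\big)
\end{equation}
for an absolute constant $C$.

Acceptance depends on $N_j$, so we account for every attempt. Since $k\ge\vartheta^{-2}$ we have
$s_j\le2^{-j/2}\vartheta f$. Since $k\ge q$ and $r=\vartheta^2$ we have
$\lambda s_j^2\lesssim2^{-j}\vartheta f$. By (P1), the conditional expectation of
$e^{\lambda C|N_j|}$ is at most $\exp(C'\lambda\vartheta2^{-j/2}\hat f_{j,i})$ for an absolute
$C'$. Let
\[
M=\prod_j\exp\big(\lambda C|N_j|-C'\lambda\vartheta2^{-j/2}\hat f_{j,i}\big),
\]
the product being over all attempts of the kind considered. It is the final value of a
nonnegative supermartingale, so $\E M\le1$. If $C_2\ge2\max\{C,C'\}$, then \eqref{eq:theta} shows
that on a clean run
\begin{equation}\label{eq:M}
e^{\lambda|\theta_i'|-\lambda\rho_i/2}\le M\,e^{\lambda|\theta_i|}\,e^{-qr/(2\sqrt n)} .
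\end{equation}

\emph{The correction.} Condition on everything before $\tilde\sigma$ is drawn. By
Lemma~\ref{lem:advance}, $\rho_i\le\vartheta$ and $v:=\lambda\rho_i\lesssim\kappa^2q\eta$. If
$|\theta_i'|<\vartheta$, then $e^{\lambda|\theta_i''|}\le e^{2q}$. Otherwise the correction
lowers $|\theta_i'|$ by $\rho_i$, unless $\hs_i'-\tilde\sigma_i$ has the wrong sign, in which case
it raises it by at most $\rho_i$. We have $k\vartheta^2\ge q\eta/\kappa$ and $q\eta\ge1$. So by
(P3) the wrong sign has probability at most $2e^{-\Omega(k\vartheta^2)}\le e^{-2v}/10$, and the
expectation of $e^{\lambda|\theta_i''|}$ is at most
\[
e^{\lambda|\theta_i'|-v}\Big(1+\frac{1-e^{-2v}}{10}\Big)\le e^{\lambda|\theta_i'|-v/2}.
\]
Combine this with \eqref{eq:M}, $\E M\le1$ and $qr\ge\kappa^2$, and sum over $i$.
\end{proof}

\section{Linear Programming Algorithm}\label{sec:alg}

We now find a first good state and prove Theorem~\ref{thm:main}. From here on $\kappa$ is a
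constant in all counts of solves. The first lemma uses the iteration of Cohen and Peng
\cite{CP}, regularized as in \cite{BLL}.

\begin{lem}[Initial Weights]\label{lem:init}
With $O(\log^2m\log(2m/n))$ solves we can find $w$ and $\hs$ such that, at $x_0$, we have $z=0$
and, with probability $0.99$, $\norm\theta_\infty\le\vartheta$.
\end{lem}
\begin{proof}
Let $\sigma(w)$ be the leverage scores at $x_0$ with weights $w$, and let
\[
F(w)=\big(w^{1+2\eta}(\sigma(w)+\tau)\big)^{1/(2+2\eta)} .
\]
Entry $i$ of $w^{1+2\eta}\sigma(w)$ is a fixed positive multiple of
$\one_i^\top\ma(\ma^\top\md\ma)^{-1}\ma^\top\one_i$. It is nondecreasing in $w$ and homogeneous of
degree $1+2\eta$. Hence $F$ contracts the metric $\norm{\log(w/w')}_\infty$ by the factor
$\frac{1+2\eta}{2+2\eta}\le0.6$.

Iterate $F$ from $w_0=\one$, replacing $\sigma(w_j)$ by an estimate $\hs_j$ that is accurate to a
factor $e^{\pm\kappa\vartheta}$. By (P3), a mean of $O(\log m/\eta)$ samples of $(\mP\Xi)^2$
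achieves this in every iteration with probability $0.99$. The numbers
$\Delta_j=\norm{\log(w_{j+1}/w_j)}_\infty$ satisfy $\Delta_0\lesssim\log(2m)$ and
$\Delta_j\le0.6\Delta_{j-1}+\kappa\vartheta$. So $\Delta_j\le3\kappa\vartheta$ for a fixed
$j=O(\log m)$. Take $\hs=\hs_j$ and $w=\hs_j+\tau$. Then $z=0$ and
$w/w_j=(w_{j+1}/w_j)^{2+2\eta}$. Therefore $\norm\theta_\infty$ is at most an absolute constant
times $\kappa\vartheta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
\emph{Schedule.} As in \cite{LS}, we start with an artificial cost. Take $w$ and $\hs$ from
Lemma~\ref{lem:init}, and let $\mu=1$ and $s=c_0:=-w\phi'(x_0)$. Then $e=0$. If the lemma
succeeds, this is a good state for the cost $c_0$, with $\Psi\le me^q$.

Call $\texttt{advance}(-r/\sqrt n)$ until $\mu\ge C_3m^3U^2$, for a large constant $C_3$. Then
add $c-c_0$ to $s$, which gives a state for the cost $c$. By Lemma~\ref{lem:barrier}(1),
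$\norm{c-c_0}_\infty\le4U$ and $1/\sqrt{\phi''}\le U$. So if the state was good, each entry of
$e$ changes by at most $8mU^2/\mu$, and $\norm e_*$ by at most $\kappa r/2$. The state therefore
remains good, by Lemma~\ref{lem:advance}. Finally, call $\texttt{advance}(r/\sqrt n)$ until
$\mu\le\epsilon/(6n)$. The total number of calls is fixed in advance and is
$O(\sqrt n\,\eta^{-1}\log(mU/\epsilon))$.

\emph{Checkpoints.} Divide the calls into blocks of $H=\lceil m/\kappa^3\rceil$, the last block
possibly being shorter, and include the initialization in the first. We abort a block of $H'$
calls if these calls use more than $C_4H'k$ solves, for a large constant $C_4$. After each block
but the last, we compute $\sigma$ exactly with $m\le H$ solves, and check that the state is good
and that $\Psi\le e^{5q/2}$. After the last block we check only that $\norm w_1\le3n$. A block that
is aborted or fails its check is run again from its start.

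We claim that each run of a block succeeds with probability at least $0.9$. Suppose that it starts
from a good state with $\Psi\le e^{5q/2}$. For the first block this has probability $0.99$. Stop
the process at the first call that is not clean or that ends with $\Psi>e^{3q}$. Until then all
states are good, by Lemma~\ref{lem:advance}. Let $\Psi_j$ be the potential after $j$ calls, or $0$
if the process stopped earlier or call $j$ was not clean. By Lemma~\ref{lem:potential},
\[
\E\Psi_j\le\Big(1-\frac{\kappa^2}{4\sqrt n}\Big)^je^{5q/2}+\frac{4m\sqrt n}{\kappa^2}e^{2q}.
\]
Since $e^q=(4m)^{1/\kappa}$ and $\kappa$ is small, this is at most $2e^{5q/2}$ for all $j$, and at
most $e^{5q/2}/100$ for $j=H$. So the process stops with probability at most
$H(2e^{-q}+2e^{-q/2})\le0.01$, and $\Psi_H>e^{5q/2}$ with probability at most $0.01$. By
Lemma~\ref{lem:advance} and Markov's inequality, the block is aborted before the process stops
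with probability at most $0.01$. Good states have $\norm w_1\le3n$, so the claim follows.

Each block is thus run $O(1)$ times in expectation. The expected number of solves is
$O(k\sqrt n\,\eta^{-1}\log(mU/\epsilon))$, which also covers the initialization. Each solve comes
with $O(1)$ products by $\ma$ or $\ma^\top$ and $O(1)$ vector operations.

\emph{Correctness.} Whatever the random choices, the final state has $x\in\Omega^\circ$,
$s\in c+\im\ma$, $\norm e_\infty\le1/10$ and $\norm w_1\le3n$, because the tests enforce this. If
$x^*$ is optimal, Lemma~\ref{lem:barrier}(3) gives
\[
c^\top(x-x^*)=s^\top(x-x^*)=\mu\sum_iw_i(a_i-e_i)\sqrt{\phi_i''}\,(x_i^*-x_i)
\le2\mu\norm w_1\le\epsilon .\qedhere
\]
\end{proof}

\section{A Lower Bound for Deterministic Algorithms}\label{sec:lower}

This section is independent of the previous three, and we reuse letters freely. Inner products and
norms are Euclidean. Fix an integer $T$ with $1\le T\le\min\{n,m-n,\sqrt m\}/500$. (If there is
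none, Theorem~\ref{thm:lower} is trivial.) We describe an adversary that answers $T$ queries and
leaves $\OPT$ undetermined.

\subsection{Spikes}

We use the following result of Cohen, Lee, Musco, Musco, Peng and Sidford.

\begin{lem}[{\cite[Lemma 1]{CLMMPS}}]\label{lem:reweight}
For every matrix $\mathbf C$ with $\ell$ columns and every $\alpha>0$, there is a diagonal matrix
$\mw$ with entries in $[0,1]$, at most $\ell/\alpha$ of them different from $1$, such that the
orthogonal projection onto $\im(\mw\mathbf C)$ has all diagonal entries at most $\alpha$.
\end{lem}

\begin{lem}[Spikes]\label{lem:spike}
Let $S\subseteq[m]$ with $|S|\ge m/5$. Given at most $\sqrt m/50$ homogeneous linear equations,
there is a solution $\Delta\in\R^m$ supported on $S$, and an index $i\in S$, such that
\[
\sqrt{2m}\le\Delta_i\le2\sqrt m,\qquad\max_{j\ne i}|\Delta_j|\le\frac14,\qquad
\sum_{j\ne i}\Delta_j^2\le\frac{\sqrt m}2 .
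\]
\end{lem}
\begin{proof}
Restricted to $S$, write the equations as $\mathbf C^\top\Delta=0$. Apply
Lemma~\ref{lem:reweight} with $\alpha=1/(8\sqrt m)$, and let $\mP$ be the projection onto
$\im(\mw\mathbf C)$. At most $0.16m<|S|$ diagonal entries of $\mw$ differ from $1$, so some $i$
has $\mw_{ii}=1$. Take $\Delta=2\sqrt m\,\mw(\mi-\mP)\one_i$. It solves the equations, and the
bounds follow from $|\mP_{ji}|\le\alpha$ and $\sum_j\mP_{ji}^2=\mP_{ii}\le\alpha$.
\end{proof}

\subsection{The Adversary}

The adversary keeps orthogonal subspaces $\cN$ and $\cL$ of $\R^m$. It has promised that
$\cN\subseteq\ker\ma^\top$ and $\cL\subseteq\im\ma$. It also keeps vectors $p$ and $s$ with
\begin{equation}\label{eq:inv}
p\perp\cL,\qquad s\perp\cN,\qquad\ip ps=m,\qquad p,s\in[1/4,\,4\sqrt m]^m .
\end{equation}
Initially $p=s=\one$ and $\cN=0$, and $\cL$ is a subspace of $\one^\perp$ of dimension $2T+1$ that
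contains a vector with no zero entry. To \emph{split} a pair $(\md,b)$ means to enlarge $\cN$ and
$\cL$ by at most one dimension each, keeping them orthogonal, so that $b=u+\md v$ with $u\in\cN$
and $v\in\cL$. For any $\ma$ that keeps the promises, this forces
\begin{equation}\label{eq:split}
v=\ma(\ma^\top\md\ma)^{-1}\ma^\top b .
\end{equation}

\begin{lem}[Splitting]\label{lem:split}
The adversary can split any $T$ adaptively chosen pairs while maintaining \eqref{eq:inv}.
\end{lem}
\begin{proof}
Let $\Gamma=\sum_j(\min\{(p_j-1)^2,1\}+\min\{(s_j-1)^2,1\})$. We show that a split increases
$\Gamma$ by at most $8\sqrt m$, so that $\Gamma\le m/8$ throughout. Call $j$ \emph{fresh} if
$|p_j-1|\le1/2$ and $|s_j-1|\le1/2$. At most $4\Gamma\le m/2$ coordinates are not fresh. Given
$(\md,b)$, choose disjoint sets $S_1,S_2$ of at least $m/5$ fresh coordinates each, such that
$d_i\le d_j$ for all $i\in S_1$ and $j\in S_2$.

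Use a tilde for the image of $\cN$, $p$, $b$ under $\md^{-1/2}$, and for the image of $\cL$, $s$
under $\md^{1/2}$. The first three conditions of \eqref{eq:inv} and the orthogonality of $\cN$ and
$\cL$ are unaffected. Our task becomes to write $\tilde b$ as the sum of a vector in the new
$\tilde\cN$ and a vector in the new $\tilde\cL$. By Lemma~\ref{lem:spike} choose $\Delta$
supported on $S_1$ and $\Delta'$ supported on $S_2$ such that
\begin{itemize}
\item $\xi=\md^{-1/2}\Delta$ and $\xi'=\md^{1/2}\Delta'$ are both orthogonal to
$\tilde\cN$, $\tilde\cL$, $\tilde p$, $\tilde s$ and $\tilde b$;
\item $\Delta\perp p-\one$ and $\Delta'\perp s-\one$.
\end{itemize}
Each of them is subject to at most $4T+5\le\sqrt m/50$ equations, as required. The new vectors are
$p+\Delta$ and $s+\Delta'$.

Only fresh coordinates change, so the entries stay in $[1/4,4\sqrt m]$. If $i$ is the position of
the spike of $\Delta$, then $\sum_{j\ne i}\Delta_j(p_j-1)=-\Delta_i(p_i-1)\le\sqrt m$. So
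$\Delta$ increases $\Gamma$ by at most $1+2\sqrt m+\sqrt m/2\le4\sqrt m$, and the same holds for
$\Delta'$. The supports are disjoint, so $\xi\perp\xi'$, and $\ip{p+\Delta}{s+\Delta'}=m$.

The choice of $S_1$ and $S_2$ gives $\norm\xi\norm{\xi'}\ge2m$. In the plane spanned by $\xi$ and
$\xi'$, consider the circle whose diameter is the segment from $0$ to $\xi'$. On it the function
$\ip\cdot\xi$ takes every value between $\pm\norm\xi\norm{\xi'}/2$. So there is $y$ in this plane
with
\[
\ip y\xi=-m,\qquad\ip y{\xi'-y}=0 .
\]
Let $\bar s$ and $\bar b$ be the projections of $\tilde s$ and $\tilde b$ onto
$(\tilde\cN+\tilde\cL)^\perp$. Note that $\tilde s-\bar s\in\tilde\cL$. Put $v_0=\bar s+y$, and
let $u_0$ be the component of $\bar b$ orthogonal to $v_0$. Add $u_0$ to $\tilde\cN$ and $v_0$ to
$\tilde\cL$. The new subspaces are orthogonal, and their sum contains $\tilde b$.

It remains to check orthogonality to the two new vectors. First,
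\[
\ip{\tilde p+\xi}{v_0}=\ip{\tilde p}{\bar s}+\ip\xi y=m-m=0 .
\]
Second, $\tilde s+\xi'=(\tilde s-\bar s)+v_0+(\xi'-y)$. The first two terms are orthogonal to
$u_0$. The third is orthogonal to $\bar b$, $\bar s$ and $y$, and hence also to $u_0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
We count the input $b=\ma^\top\one$ as the first of $T$ queries. The matrix $\ma$ will have
orthonormal columns. The adversary maintains its restriction to a subspace $Y\subseteq\R^n$, as an
isometry $\iota:Y\to\cL$, starting from $Y=0$.
\begin{itemize}
\item To answer $\ma y$, it extends $\iota$ so that $y\in Y$, and returns $\iota(y)$.
\item To answer $\ma^\top b'$, it splits $(\mi,b')$ to obtain $v$, extends $\iota$ so that
$v\in\iota(Y)$, and returns $\iota^{-1}(v)$.
\item To answer $(\ma^\top\md\ma)^{-1}y$, it extends $\iota$ so that $y\in Y$, splits
$(\md,\iota(y))$ to obtain $v$, extends $\iota$ so that $v\in\iota(Y)$, and returns
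$\iota^{-1}(v)$.
\end{itemize}
The extensions exist because $\dim Y\le2T<\min\{n,\dim\cL\}$. By \eqref{eq:split} and
$\ma^\top\ma=\mi$, the answers are correct for every isometry $\ma$ that extends $\iota$ and has
$\cL\subseteq\im\ma\subseteq\cN^\perp$. No such $\ma$ has a zero row, by the initial choice of
$\cL$.

At the end $\dim\cL\le3T+1<n$ and $\dim\cN\le T<m-n$. By \eqref{eq:inv} there is one such matrix
with $\ma^\top p=0$, and another with $s\in\im\ma$. For the first, $x=\one+128p$ is feasible, so
$\OPT\le-33m$. For the second, every feasible $x$ has $\ip sx=\ip s\one$, so
\[
\ip\one x\le4\ip sx=4\ip s\one\le16\ip sp=16m
\]
and $\OPT\ge-16m$. The algorithm receives the same answers in both cases, and no number is within
$8m$ of both values.
\end{proof}

\end{document}
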